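\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\swapnumbers
\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\bS{{\mathbb S}}
\def\bL{{\mathbf L}}
\def\bB{{\mathbf B}}
\def\cB{{\mathcal B}}
\def\cC{{\mathcal C}}
\def\cL{{\mathcal L}}
\def\se{{\mathsf e}}
\def\hM{{\widehat M}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator*{\Res}{Res}

\begin{document}

\title[Global Birkhoff coordinates for elliptic many-body systems]
{The elliptic Calogero--Moser and Ruijsenaars--Schneider systems have global Birkhoff coordinates}
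\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that the real elliptic Calogero--Moser and Ruijsenaars--Schneider
systems, with any number of particles and any repulsive coupling, have global
real analytic Birkhoff coordinates. The actions are integrals over the spectral
gaps of a periodic Lax operator. They generate a torus action with a proper
momentum map, and a Liouville flow spreads the normal form at the equilibrium
over the whole phase space.
\end{abstract}

\maketitle

\section{The main result}
\label{sec:result}

Fix an integer $n\geq2$ and a number $\ell>0$. The phase space of $n$ ordered
particles, moving periodically with spatial period $\ell$, is
$$ \hM=\{(x,p)\in\R^n\times\R^n \mid x_1<\dots<x_n<x_1+\ell\},
   \qquad \omega=\sum_a dp_a\wedge dx_a . $$
Hamilton's equations are $\dot x_a=\partial H/\partial p_a$ and
$\dot p_a=-\partial H/\partial x_a$. The centre of mass splits off as a
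symplectic factor $T^*\R$, and the other factor is
$$ M=\Big\{(x,p)\in\hM \ \Big|\ \sum x_a=\sum p_a=0\Big\}. $$
We extend the indices to $\Z$ by $x_{a+n}=x_a+\ell$ and $p_{a+n}=p_a$, and we
write $x_{ab}=x_a-x_b$.

\begin{Definition} \label{def:systems}
The \textbf{elliptic Calogero--Moser system} (CM), with coupling $g>0$, has
the Hamiltonian
$$ H=\frac12\sum_{a=1}^n p_a^2+g^2\sum_{1\leq a<b\leq n}V(x_{ab}),
   \qquad V(x)=\sum_{m\in\Z}\frac1{\sinh^2(x-m\ell)} . $$
The \textbf{elliptic Ruijsenaars--Schneider system} (RS), with coupling
$0<g\leq\pi/2$, has the Hamiltonian
$$ H=\sum_{a=1}^n\cosh p_a\prod_{\substack{1\leq b\leq n\\ b\neq a}}f(x_{ab}),
   \qquad
   f(x)=\prod_{m\in\Z}\Big(1+\frac{\sin^2g}{\sinh^2(x-m\ell)}\Big)^{1/2}. $$
\end{Definition}

If $\wp$ is the Weierstrass function with periods $\ell$ and $i\pi$, then
$V-\wp$ is constant and $f^2$ is a positive multiple of $\wp-\wp(ig)$. So, up
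to rescaling, these are the repulsive systems of Calogero \cite{Ca} and
Ruijsenaars \cite{R87}, for all rectangular lattices and all couplings.

Both systems have a Lax matrix. We write it as the Bloch transform of a
periodic Hermitian matrix $\bL=(\bL_{ab})_{a,b\in\Z}$:
\begin{align*}
 \text{(CM)}\qquad & \bL_{aa}=p_a,\qquad
     \bL_{ab}=\frac{ig}{\sinh x_{ab}}\quad(a\neq b);\\
 \text{(RS)}\qquad & \bL_{ab}=\sqrt{v_av_b}\,\frac{\sinh ig}{\sinh(x_{ab}+ig)},
   \qquad v_a=e^{p_a}\prod_{b\in\Z\smallsetminus\{a\}}
          \Big(1+\frac{\sin^2g}{\sinh^2x_{ab}}\Big)^{1/2}.
\end{align*}
The \textbf{Lax matrix} is the $n\times n$ matrix
\begin{equation} \label{Lax}
 L(z)_{ab}=\sum_{m\in\Z}e^{mz}\,\bL_{a,b+mn},\qquad |\re z|<\ell .
\end{equation}
Put $\se(k)=k$ for CM and $\se(k)=e^k$ for RS, and let
$$ F(k,z)=\det\big(\se(k)-L(z)\big). $$
The coefficients of this characteristic polynomial are the commuting integrals
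of the system. Two points are \textbf{isospectral} if they have the same
function $F$.

For real $y$, the eigenvalues of $L(iy)$ have the form $\se(k_j(y))$ with real
$k_1(y)\leq\dots\leq k_n(y)$. The range $[\alpha_j,\beta_j]$ of $k_j$ is the
$j$th \textbf{band}. We will see that $\beta_j\leq\alpha_{j+1}$. We will also
see that, for $k$ in the $j$th \textbf{gap} $(\beta_j,\alpha_{j+1})$, the
equation $F(k,z)=0$ has exactly one solution $z$ modulo $2\pi i$ with
$0<\re z<\ell$. Let $u(k)$ be its real part, and define the \textbf{actions}
\begin{equation} \label{actions}
 I_j=\frac1{2\pi}\int_{\beta_j}^{\alpha_{j+1}}u(k)\,dk,\qquad j=1,\dots,n-1 .
\end{equation}

Our result is that these actions belong to a single global chart.

\begin{Theorem} \label{main}
For each system in Definition~\ref{def:systems}, there is a real analytic
symplectomorphism
$$ (\xi,\eta)\colon (M,\omega)\longrightarrow
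   \Big(\R^{2n-2},\ \sum_j d\eta_j\wedge d\xi_j\Big) $$
onto $\R^{2n-2}$ such that $I_j=\frac12(\xi_j^2+\eta_j^2)$ for all $j$. The
Hamiltonian $H$ and the coefficients of the characteristic polynomial of
$L(z)$ are real analytic functions of $(I_1,\dots,I_{n-1})\in[0,\infty)^{n-1}$.
\end{Theorem}

Such coordinates are called \textbf{global Birkhoff coordinates}. The
corresponding polar coordinates are action-angle variables for all the
invariant tori at once, including the degenerate ones. The proof of
Theorem~\ref{main} is completed in Section~\ref{sec:liouville}. It has the
following consequences for the spectral problem and for the dynamics.

\begin{Corollary} \label{cor}
For each system in Definition~\ref{def:systems}, the following hold on $M$.
\begin{itemize}
\item[(i)] Every isospectral set is a single torus. Its dimension is the
number of non-empty gaps, and the flow of $H$ on it is linear.
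\item[(ii)] The actions give a bijection from the set of isospectral classes
onto $[0,\infty)^{n-1}$.
\item[(iii)] All the gaps are empty if and only if the particles are
equidistant and $p=0$.
\end{itemize}
\end{Corollary}

\begin{proof}
The function $F$ determines the actions by \eqref{actions}, and the actions
determine $F$ by Theorem~\ref{main}. So the isospectral sets are the fibres of
the map $(\xi,\eta)\mapsto(\frac12(\xi_j^2+\eta_j^2))_j$. Also, $I_j>0$
exactly when the $j$th gap is non-empty. This gives (i) and (ii). Exactly one
point has $I=0$, and Lemma~\ref{equilibrium} identifies it.
\end{proof}

\medskip

Here is the plan of the proof. We first show that, for every $k$ in a strip
about the real axis, $F(k,\cdot)$ has exactly two zeros in a period cylinder.
So $\bL$ has the band structure of a second order operator, although it has
infinitely many non-zero diagonals. It follows that $I=(I_1,\dots,I_{n-1})$ is
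real analytic and proper. Next we show that the flows of the $I_j$ are
$2\pi$-periodic near the equilibrium, and hence everywhere. We then use the
idea of Karshon and Ziltener \cite{KZ}. On an exact symplectic manifold, an
invariant Liouville flow rescales the momentum map. If the momentum map is
proper, this flow is complete, and it turns a local normal form into a global
one. Thus we never have to write down angle variables, continue them across
the degenerate tori, or solve an inverse spectral problem. The price is that
we obtain a formula for the actions but no closed formula for the angles.

\medskip

Global action-angle maps are known for degenerations of our two systems.
\begin{itemize}
\item[(i)]
Ruijsenaars constructed them for the rational and hyperbolic systems
\cite{R88} and for the trigonometric systems \cite{R95}. These constructions
diagonalize a Lax matrix with no spectral parameter, and they do not cover the
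elliptic systems; see the survey \cite{R99}.
\item[(ii)]
Henrici and Kappeler \cite{HK} constructed global Birkhoff coordinates for the
periodic Toda lattice, following the approach to the KdV equation in
\cite{KaP}. There the spectral curves are hyperelliptic.
\end{itemize}
For the elliptic systems, Krichever \cite{Kr} and Krichever and Zabrodin
\cite{KrZ} linearized the complexified flows on the Jacobians of smooth
spectral curves. Periods of $k\,dz$ are known to be local complex actions; see
\cite{KrP}. These results do not describe the real phase space globally. To
our knowledge, the existence of global action-angle coordinates has been open
for both elliptic systems when $n\geq3$.

Several ingredients below have older sources. Formula \eqref{actions} is
modelled on the formula of Flaschka and McLaughlin \cite{FM} for KdV and Toda.
A related description of real Calogero--Moser curves by slit domains appears in
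the work of Nekrasov and Okounkov \cite{NO}. Lemma~\ref{Lax form} is a version
of the $r$-matrix formulas of \cite{Sk,NKSR}; we prove it because its
normalization matters. The proof of Lemma~\ref{periodic} uses the
factorization method of Reyman and Semenov-Tian-Shansky \cite{RSTS}.

\section{The Lax matrix}
\label{sec:lax}

In this section we continue $L(z)$ to the whole plane and locate its
eigenvalues. We write
$$ X=\diag(x_1,\dots,x_n),\qquad \Lambda=2\ell\Z+2\pi i\Z,\qquad
   \bS=\{k\in\C \mid |\im k|<g\}. $$
For $x\notin\ell\Z+i\pi\Z$ and $|\re z|<\ell$, let
$$ \varphi(x,z)=\sum_{m\in\Z}\frac{e^{mz}}{\sinh(x-m\ell)},\qquad
   \varphi_0(z)=\sum_{m\neq0}\frac{e^{mz}}{\sinh(-m\ell)} . $$

\begin{Lemma} \label{phi}
The functions $\varphi(x,\cdot)$ and $\varphi_0$ extend to meromorphic
$2\pi i$-periodic functions on $\C$. Their poles are simple and lie on
$\ell+\Lambda$. Their residues at $z=\ell$ are $2e^x$ and $2$, and
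$$ \varphi(x,z+2\ell)=e^{2x}\varphi(x,z),\qquad
   \varphi_0(z+2\ell)=\varphi_0(z)+2 . $$
\end{Lemma}

\begin{proof}
Write $\varphi=\varphi^++\varphi^-$, where $\varphi^+$ is the sum over
$m\geq1$. The series $\varphi^+$ converges for $\re z<\ell$, and $\varphi^-$
converges for $\re z>-\ell$. Summing geometric series gives
$$ e^{-x}\varphi^\pm(x,z+\ell)-e^{x}\varphi^\pm(x,z-\ell)
   =\pm\frac{2e^z}{e^z-1}\qquad\text{for } \pm\re z<0 . $$
These identities continue $\varphi^\pm$ meromorphically and give the residue.
Their sum is the functional equation. For $\varphi_0$, put $x=0$ and omit the
term $m=0$; this adds $2$ to the sum of the right hand sides.
\end{proof}

For CM, the entries of $L(z)$ are $ig\varphi(x_{ab},z)$ off the diagonal and
$p_a+ig\varphi_0(z)$ on it. For RS they are
$\sqrt{v_av_b}\,\sinh(ig)\,\varphi(x_{ab}+ig,z)$. So $L$ is meromorphic and
$2\pi i$-periodic, $L(z)^*=L(-\bar z)$, and
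\begin{equation} \label{shift}
 L(z+2\ell)=\begin{cases}
   e^{2X}L(z)e^{-2X}+2ig & \text{for CM},\\
   e^{2ig}\,e^{2X}L(z)e^{-2X} & \text{for RS}.\end{cases}
\end{equation}
Its poles are simple, lie on $\ell+\Lambda$, and have residues of rank one:
\begin{equation} \label{residue}
 \Res_{z=\ell}L(z)=c\,e^Xrr^Te^{-X}.
\end{equation}
Here $r$ is a column vector with positive entries. For CM we have $r_a=1$ and
$c=2ig$. For RS we have $r_a=\sqrt{v_a}$ and $c=2ie^{ig}\sin g$.

Let $\cL$ be the line $ig+\R$ for CM and the line $e^{ig}\R$ for RS. It does
not meet $\se(\bS)$. The next lemma is the basis of Section~\ref{sec:bands}.

\begin{Lemma} \label{location}\
\begin{enumerate}
\item For real $y$, the matrix $L(iy)$ is Hermitian. For RS it is positive
definite.
\item If $k\in\bS$, $0<\re z<\ell$ and $F(k,z)=0$, then
$\im k\leq g\re z/\ell$.
\item If $\re z=\ell$ and $z$ is not a pole, then all the eigenvalues of
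$L(z)$ lie on $\cL$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Write $z=s\ell+iy$ with $0\leq s\leq1$, and let $N=e^{-sX}L(z)e^{sX}$. Then
$N^*=e^{sX}L(z-2s\ell)e^{-sX}$. For $s=0$ this says that $N$ is Hermitian. For
$s=1$, \eqref{shift} says that $N-ig$ (for CM) or $e^{-ig}N$ (for RS) is
Hermitian. This proves (3).

Let $s<1$. For a Schwartz function $h(t)=\int e^{i\nu t}\rho(\nu)\,d\nu$, let
$h^\sharp$ be the matrix with entries $\sum_m e^{imy}h(x_{ab}-m\ell)$. By
Poisson summation,
$$ h^\sharp=\frac{2\pi}{\ell}\sum_{\nu\in(y+2\pi\Z)/\ell}\rho(\nu)\,w_\nu w_\nu^*,
   \qquad w_\nu=(e^{i\nu x_a})_{a=1}^n . $$
The vectors $w_\nu$ span $\C^n$, by Vandermonde's formula.

For CM and $s>0$, we have $(N-N^*)/2i=gs-gh^\sharp$, where
$$ h(t)=\frac{\sinh st}{\sinh t},\qquad
   \rho(\nu)=\frac{\sin\pi s}{2(\cosh\pi\nu+\cos\pi s)}>0 . $$
So every eigenvalue of $N$ has imaginary part at most $gs$.

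For RS, we have $N=\diag(r)\,h^\sharp\diag(r)$, where
$$ h(t)=\frac{e^{-st}\sinh ig}{\sinh(t+ig)},\qquad
   \rho(\nu)=\frac{e^{igs-g\nu}\sin g}{1+e^{i\pi s-\pi\nu}} . $$
(Both transforms are classical; the second follows from that of $1/\cosh$.)
The values of $\rho$ are non-zero and have arguments in $[gs-\pi s,\,gs]$, an
interval of length less than $\pi$. So the same holds for $\psi^*N\psi$
whenever $\psi\neq0$, and hence for the eigenvalues of $N$. This proves (1)
and (2).
\end{proof}

Let $\sigma\subset\R$ be the union of the bands. The following facts are used
in Lemma~\ref{proper}.

\begin{Lemma} \label{energy}
On $M$, the Hamiltonian $H$ is proper and is determined by $F$. It is bounded
on any subset of $M$ on which $\sigma$ is uniformly bounded. The mean over $y$
of $\sum_jk_j(y)$ is constant on $M$.
\end{Lemma}

\begin{proof}
Properness holds because $V>0$ and $f>1$, and both tend to infinity at
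collisions. For CM, the mean of $\tr L(iy)$ is $\sum p_a=0$, and the mean of
$\tr L(iy)^2$ is $2H$ plus a constant.

For RS, $\varphi(\cdot,z)$ has simple poles on $\ell\Z+i\pi\Z$ and has the
multipliers $e^z$ and $-1$. So it is an exponential times a quotient of two
Weierstrass sigma functions. Frobenius' determinant formula then gives the
following identity of Ruijsenaars \cite{R87}. The sum of the principal
$s\times s$ minors of $L(z)$ equals $c_s(z)H_s$, where $c_s$ does not depend on
$(x,p)$ and
$$ H_s=\sum_{\substack{J\subset\{1,\dots,n\}\\ |J|=s}}\ \prod_{a\in J}e^{p_a}
       \prod_{a\in J,\ b\notin J}f(x_{ab}) . $$
By Lemma~\ref{location}(1), $c_s(iy)>0$. On $M$ we have $H_n=1$ and
$H=\frac12(H_1+H_{n-1})$. The claims follow.
\end{proof}

\section{Bands and gaps}
\label{sec:bands}

Throughout this section we fix an arbitrary point of $\hM$. We regard
$F(k,\cdot)$ as a function on the cylinder $\cC=\{|\re z|<\ell\}/2\pi i\Z$. It
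satisfies $F(\bar k,-\bar z)=\overline{F(k,z)}$.

\begin{Proposition} \label{two zeros}
For every $k\in\bS$, the function $F(k,\cdot)$ has exactly two zeros in $\cC$,
counted with multiplicity. They depend continuously on $k$ as an unordered
pair.
\end{Proposition}

\begin{proof}
The residues of $L$ have rank one, so $F(k,\cdot)$ has at most simple poles.
Hence
$$ P(\kappa,z)=(\cosh z-\cosh\ell)\det(\kappa-L(z)) $$
is holomorphic for $|\re z|<3\ell$. If $\re z=\ell$ and $z$ is not a pole, the
roots of $P(\cdot,z)$ lie on $\cL$, by Lemma~\ref{location}(3). The polynomial
$P(\cdot,\ell)$ is not zero, because the trace $\tau=c\,r^Tr$ of
\eqref{residue} is not zero. By Hurwitz's theorem its roots also lie on $\cL$.
So, for $k\in\bS$, the function $P(\se(k),\cdot)$ has no zeros on
$\re z=\ell$, and by symmetry none on $\re z=-\ell$. By the argument
principle, its zeros in $\cC$ vary continuously, and their number does not
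depend on $k$.

We count them for large positive $\kappa=\se(k)$. As $\kappa\to\infty$, the
function $\kappa^{-n}P(\kappa,z)$ tends to $\cosh z-\cosh\ell$. So there are
exactly two zeros with $|\re z|\leq2\ell$, one near $\ell$ and one near
$-\ell$. We must check that they lie in $\cC$.

Near $z=\ell$, the matrix $L(z)$ has a simple eigenvalue $\tau/(z-\ell)+O(1)$.
This function maps a punctured disc about $\ell$ conformally onto a punctured
neighbourhood of infinity, and it maps the vertical diameter into $\cL$. So it
maps the two half-discs to opposite sides of $\cL$. The left half goes to the
side into which $-\tau$ points. The direction of $-\tau$ is $-i$ for CM and
$-ie^{ig}$ for RS. In both cases this side contains the positive real axis.
Hence the zero near $\ell$ has $\re z<\ell$. The other zero is its mirror
image.
\end{proof}

\begin{Lemma} \label{bands}
We have $\alpha_1<\beta_1\leq\alpha_2<\beta_2\leq\dots\leq\alpha_n<\beta_n$.
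For $k\in(\alpha_j,\beta_j)$, the two zeros of $F(k,\cdot)$ are distinct and
imaginary. At an endpoint of a band, they form one imaginary double zero.
\end{Lemma}

\begin{proof}
The order of a zero $z$ of $F(k,\cdot)$ is at least $\dim\ker(\se(k)-L(z))$.
So, for each real $k$, at most two pairs $(j,y)$ with $y\in\R/2\pi\Z$ satisfy
$k_j(y)=k$. In particular $k_j$ is not constant. Being continuous and periodic,
it takes each value in $(\alpha_j,\beta_j)$ at least twice. So such a value
lies in no other band. Since $k_j\leq k_{j+1}$, this proves the first two
claims.

Suppose that $k=k_j(y)$ and that $iy$ is a simple zero of $F(k,\cdot)$. Then
the eigenvalue is simple, so $k_j$ is analytic near $y$, and $k_j'(y)\neq0$.
Thus $k$ is not an extreme value of $k_j$.
\end{proof}

The next lemma provides the function that we integrate in
Section~\ref{sec:actions}.

\begin{Lemma} \label{zeta}\
\begin{enumerate}
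\item For $k\in\bS\smallsetminus\sigma$, the function $F(k,\cdot)$ has exactly
one zero $z_+(k)\in\cC$ with positive real part. The function $u=\re z_+$ is
harmonic on $\bS\smallsetminus\sigma$, and
$u(k)\geq(\ell/g)\max(\im k,0)$.
\item There is a holomorphic function $\zeta$ on
$(\bS\smallsetminus\R)\cup\bigcup_j(\alpha_j,\beta_j)$ such that
$\zeta\equiv z_+$ modulo $2\pi i$ for $\im k>0$, and
$\zeta(\bar k)=-\overline{\zeta(k)}$. Each value $\zeta(k)$ is a simple zero
of $F(k,\cdot)$. The function $\zeta$ extends continuously to the real axis
from each side, and $\zeta(k+i0)-\zeta(k-i0)=2u(k)$ in the gaps.
\end{enumerate}
\end{Lemma}

\begin{proof}
For $k$ in the connected set $\bS\smallsetminus\sigma$ there are no imaginary
zeros. For large positive $k$ there is one zero in each half of $\cC$. So this
holds throughout the set. These zeros are simple, so they are holomorphic in
$k$. The inequality is Lemma~\ref{location}(2).

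For (2), lift $z_+$ to a holomorphic function $\zeta$ on the upper half of
$\bS$. It extends continuously to $\R$, by Proposition~\ref{two zeros}. Its
values on $\sigma$ are imaginary, by Lemma~\ref{bands}. Now apply the Schwarz
reflection principle.
\end{proof}

\section{The actions}
\label{sec:actions}

We now prove the two global properties of $I$ that we need. Note that
$I_j\geq0$.

\begin{Lemma} \label{analytic}
Let $\Gamma\subset\bS$ be a positively oriented simple closed curve that meets
$\R$ in two points, one in $(\alpha_j,\beta_j)$ and one in
$(\alpha_{j+1},\beta_{j+1})$. Then
\begin{equation} \label{contour}
 I_j=\frac1{4\pi}\oint_\Gamma k\,d\zeta(k).
\end{equation}
The function $I_j$ is real analytic on $\hM$.
\end{Lemma}

\begin{proof}
Shrink $\Gamma$ onto $[\beta_j,\alpha_{j+1}]$. By Lemma~\ref{zeta}(2), we get
$\oint_\Gamma\zeta\,dk=-4\pi I_j$. Integration by parts gives \eqref{contour}.

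The band edges are continuous on $\hM$, so the same $\Gamma$ works for all
nearby points of $\hM$. Along $\Gamma$, the value $\zeta(k)$ is a simple zero
of $F(k,\cdot)$. By the implicit function theorem, $d\zeta$ depends
analytically on $(x,p)$.
\end{proof}

\begin{Lemma} \label{proper}
The map $I\colon M\to\R^{n-1}$ is proper.
\end{Lemma}

\begin{proof}
On $(\alpha_j,\beta_j)$, write $\zeta(k)=iy(k)$. Just above this interval we
have $\re\zeta\geq(\ell/g)\im k$. So the Cauchy--Riemann equations give
$|y'|\geq\ell/g$. The function $y$ is injective modulo $2\pi$, because
$k=k_j(y(k))$. Hence
$$ \beta_j-\alpha_j\leq2\pi g/\ell . $$

Next, let $k_0$ be a point of a gap at distance at least $g$ from $\sigma$.
Apply the mean value property of $u$ to circles about $k_0$ whose radii tend
to $g$. By Lemma~\ref{zeta}(1), $u(k_0)\geq\ell/\pi$. Hence
$$ I_j\geq\frac{\ell}{2\pi^2}\,(\alpha_{j+1}-\beta_j-2g). $$

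So a bound on $I$ gives a bound on the diameter of $\sigma$. By
Lemma~\ref{energy}, it gives a bound on $\sigma$ itself, and therefore on the
proper function $H$.
\end{proof}

\section{The flow of an eigenvalue}
\label{sec:flow}

This section contains the computation that is used in
Section~\ref{sec:torus}. Fix $w$ with $|\re w|<\ell$. Let $k$ be a complex
valued analytic function on an open subset of $\hM$ such that $\kappa=\se(k)$
is a simple eigenvalue of $L(w)$. Let $\Pi$ be its spectral projection. A dot
denotes the derivative along the complex Hamiltonian vector field of $k$.
Define a matrix $B(z)$ by
\begin{equation} \label{B}
 B_{ab}(z)=\Pi_{ab}\,e^{-x_{ab}}\varphi(x_{ab},z-w+\ell)\quad(a\neq b),\qquad
 B_{aa}(z)=\Pi_{aa}\,\varphi_0(z-w+\ell)+D_a .
\end{equation}
The numbers $D_a$ are determined by the condition
\begin{equation} \label{gauge}
 \dot r+A^Tr=0,\qquad\text{where } A=e^{-X}\big(B(\ell)-\dot X\big)e^X .
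\end{equation}
They depend holomorphically on $w$, $k$ and $\Pi$.

\begin{Lemma} \label{Lax form}
We have $\dot x_a=\Pi_{aa}$ and $\dot L(z)=[B(z),L(z)]$. The matrix $B$ is
$2\pi i$-periodic. Its poles are simple and lie on $w+\Lambda$, its residue at
$z=w$ is $2\Pi$, and
\begin{equation} \label{B shift}
 B(z+2\ell)=e^{2X}B(z)e^{-2X}+2\dot X .
\end{equation}
\end{Lemma}

\begin{proof}
Write $\Pi=\psi\chi^T$ with $\chi^T\psi=1$. Extend $\psi$ and $\chi$ to $\Z$
by $\psi_{a+n}=e^w\psi_a$ and $\chi_{a+n}=e^{-w}\chi_a$. In this proof, sums
run over $\Z$ unless we say otherwise; they all converge absolutely. We have
\begin{equation} \label{eigen}
 \sum_b\bL_{ab}\psi_b=\kappa\psi_a,\qquad
 \sum_b\chi_b\bL_{ba}=\kappa\chi_a,\qquad
 d\kappa=\sum_{a=1}^n\sum_b\chi_a\,(d\bL_{ab})\,\psi_b .
\end{equation}
In both systems this gives
$\dot x_a=\partial k/\partial p_a=\chi_a\psi_a=\Pi_{aa}$. The properties of
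$B$ now follow from Lemma~\ref{phi}.

Let $K=\dot L-[B,L]$. It has no pole at $w$, because $[\Pi,L(w)]=0$. By
\eqref{shift} and \eqref{B shift},
\begin{equation} \label{K shift}
 K(z+2\pi i)=K(z),\qquad K(z+2\ell)=\mu\,e^{2X}K(z)e^{-2X},
\end{equation}
where $\mu=1$ for CM and $\mu=e^{2ig}\neq1$ for RS. By \eqref{residue} and
\eqref{gauge},
$$ \Res_{z=\ell}K=c\,e^X(\dot r-Ar)\,r^Te^{-X}. $$

\smallskip
\emph{Reduction to the diagonal.}
Suppose that each $K_{aa}$ has mean zero on a vertical line with
$-\ell<\re z<\re w$. By \eqref{K shift} it also has mean zero on the translate
of this line by $2\ell$. So its residue at $\ell$ vanishes. Thus $\dot r=Ar$,
and $K$ is entire. By \eqref{K shift}, the term $e^{mz}$ can occur in the
Fourier series of $K_{ab}$ only if $e^{2m\ell}=\mu e^{2x_{ab}}$. This forces
$a=b$ and $m=0$, so $K=0$.

It remains to compute these means. On such a line, $B$ is obtained as in
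\eqref{Lax} from the matrix with entries $\bB_{aa}=D_a$ and
$\bB_{ab}=\psi_a\chi_b(\coth x_{ab}-1)$ for $a\neq b$. So the mean of
$[B,L]_{aa}$ is $\sum_b(\bB_{ab}\bL_{ba}-\bL_{ab}\bB_{ba})$. The terms that
come from the constant $-1$ cancel by \eqref{eigen}, and we are left with
$$ T_a=\sum_{b\neq a}\coth x_{ab}\,
       \big(\chi_a\bL_{ab}\psi_b+\chi_b\bL_{ba}\psi_a\big). $$
The mean of $\dot L_{aa}$ is $\dot\bL_{aa}$. So we must show that
$\dot\bL_{aa}=T_a$.

\smallskip
\emph{The case CM.}
The derivative of $1/\sinh t$ is $-\coth t/\sinh t$. So \eqref{eigen} gives
$\partial k/\partial x_a=-T_a$, that is, $\dot p_a=T_a$.

\smallskip
\emph{The case RS.}
Here $\bL_{aa}=v_a$. Put $U_\pm(t)=\coth t-\coth(t\pm ig)$. We have
$\log v_a=p_a+\sum_{b\neq a}h(x_{ab})$, where $h$ is even and
$2h'=-U_+-U_-$. Let $\partial_a$ denote the derivative in $x_a$ with $v$ held
fixed. By the chain rule,
$$ \dot p_a=-\partial_ak-\sum_{b\neq a}h'(x_{ab})(\dot x_a+\dot x_b),
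   \qquad\text{so}\qquad
   \frac{\dot v_a}{v_a}=-\partial_ak-2\sum_{b\neq a}h'(x_{ab})\,\dot x_b . $$
Computing $\partial_ak$ from \eqref{eigen}, we obtain
\begin{equation} \label{vdot}
\begin{split}
 \frac{\kappa\dot v_a}{v_a}
  ={}&\sum_{b\neq a}\Big(\coth(x_{ab}+ig)\,\chi_a\bL_{ab}\psi_b
        +\coth(x_{ab}-ig)\,\chi_b\bL_{ba}\psi_a\Big)\\
   &+\kappa\sum_{b\neq a}(U_++U_-)(x_{ab})\,\chi_b\psi_b .
\end{split}
\end{equation}
On the other hand, for $b,b'\neq a$ we have
\begin{equation} \label{trig}
 \bL_{ba}\bL_{ab'}\,(\coth x_{ab}+\coth x_{ab'})
   =v_a\bL_{bb'}\big(U_-(x_{ab})+U_+(x_{ab'})\big).
\end{equation}
With $s=x_{ab}$ and $t=x_{ab'}$, this follows from the identity
$$ \sinh(t-s+ig)\sinh(s+t)=\sinh t\,\sinh(t+ig)-\sinh s\,\sinh(s-ig). $$
In $\kappa T_a$, expand $\kappa\psi_a$ and $\kappa\chi_a$ by \eqref{eigen}.
The terms that contain $\bL_{aa}$ add up to $v_aT_a$. Applying \eqref{trig} to
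the other terms gives
$$ \frac{\kappa T_a}{v_a}=T_a+\sum_{b,b'\neq a}\chi_b\bL_{bb'}\psi_{b'}
     \big(U_-(x_{ab})+U_+(x_{ab'})\big). $$
Now use $\sum_{b'\neq a}\bL_{bb'}\psi_{b'}=\kappa\psi_b-\bL_{ba}\psi_a$ in the
terms with $U_-$, and the analogous formula for $\chi$ in the terms with
$U_+$. The result is the right hand side of \eqref{vdot}. Hence
$\dot v_a=T_a$.
\end{proof}

\section{The torus action}
\label{sec:torus}

Our goal here is to show that $I$ is the momentum map of a torus action. By
analyticity, it will be enough to work near one point. Let $m_*\in M$ be the
point where $p=0$ and $x_{a+1}-x_a=\ell/n$ for all $a$.

\begin{Lemma} \label{equilibrium}
At $m_*$ all the gaps are empty. For each $j\leq n-1$ there is a point
$z_j\in i[0,2\pi)$ with the following properties.
\begin{enumerate}
\item At $m_*$, the eigenvalue $\se(\beta_j)$ of $L(z_j)$ has multiplicity
two. It has orthogonal eigenvectors $\psi_j^+$ and $\psi_j^-$ whose entries
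have modulus one.
\item Let $\gamma_j$ be a sufficiently small positively oriented circle about
$z_j$. On a neighbourhood of $m_*$ in $\hM$,
\begin{equation} \label{local action}
 I_j=\frac1{4\pi}\oint_{\gamma_j}k(w)\,dw ,
\end{equation}
where $\se(k(w))$ is a simple eigenvalue of $L(w)$ that is holomorphic near
$\gamma_j$.
\item At $m_*$, the function $k(w)$ and its spectral projection $\Pi_j(w)$
extend holomorphically to the disc bounded by $\gamma_j$, and $\Pi_j(z_j)$ is
the orthogonal projection onto $\C\psi_j^+$.
\end{enumerate}
\end{Lemma}

\begin{proof}
At $m_*$, the entry $\bL_{ab}$ depends only on $a-b$. Put
$E(z)=\sum_{b\in\Z}\bL_{0b}e^{bz/n}$. For $s=0,\dots,n-1$, the vector
$(e^{a(z+2\pi is)/n})_{a=1}^n$ is an eigenvector of $L(z)$ with eigenvalue
$E(z+2\pi is)$. These vectors form a basis, which is orthogonal when $z$ is
imaginary. The set $\se(\sigma)=E(i\R)$ is connected, so
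$\beta_j=\alpha_{j+1}$ for all $j$.

Let $z_j$ be the double zero of $F(\beta_j,\cdot)$. The function $k_j$ attains
its maximum there, and $k_{j+1}$ attains its minimum there. So $\se(\beta_j)$
is an eigenvalue of multiplicity at least two, and Proposition~\ref{two zeros}
shows that the multiplicity is exactly two. This proves (1).

Write the two corresponding branches of eigenvalues as $\se(k^\pm(z))$. The
zero $z_j$ has order two, so both $k^+$ and $k^-$ have non-zero derivative at
$z_j$. They are different functions, because the two zeros are distinct inside
a band. The function $\zeta$ is holomorphic in a punctured disc about
$\beta_j$. So, modulo $2\pi i$, it is the inverse of one of the two branches.
We call this branch $k^+$, and we call its eigenvector at $z_j$ $\psi_j^+$.
This gives (3).

If $\gamma_j$ is small, then $\se(k^+)$ is a simple eigenvalue on an annulus
around $\gamma_j$. At nearby points of $\hM$, it persists as a simple
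eigenvalue $\se(k(w))$. On a thinner annulus, $k(w)$ is univalent, with
inverse $\zeta$ modulo $2\pi i$. Substituting $k=k(w)$ in \eqref{contour}
gives (2).
\end{proof}

We choose the circles so small that, modulo $\Lambda$, each $z_{j'}$ is either
the centre of $\gamma_j$ or lies outside $\gamma_j$. Let $Y_j$ be the
Hamiltonian vector field of $I_j$. It vanishes at $m_*$, where $I_j$ attains
its minimum. Let $B_w(z)$ be the matrix \eqref{B} that corresponds to $k(w)$,
and put
$$ \cB_j(z)=\frac1{4\pi}\oint_{\gamma_j}B_w(z)\,dw,
   \qquad z\notin\gamma_j+\Lambda . $$
By \eqref{local action} and Lemma~\ref{Lax form}, near $m_*$ we have
\begin{equation} \label{action flow}
 Y_jL(z)=[\cB_j(z),L(z)] .
\end{equation}
Also, $Y_j(\sum x_a)=\frac1{4\pi}\oint\tr\Pi_j\,dw=0$, and $Y_j(\sum p_a)=0$
by translation invariance. So $Y_j$ is tangent to $M$, and it restricts to the
Hamiltonian vector field of $I_j|_M$. From now on we work on $M$.

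\begin{Lemma} \label{periodic}
The vector fields $Y_1,\dots,Y_{n-1}$ generate a real analytic Hamiltonian
action of $(\R/2\pi\Z)^{n-1}$ on $M$, with momentum map $I$. This action
preserves $F$.
\end{Lemma}

\begin{proof}
By \eqref{action flow}, the flow of $Y_j$ near $m_*$ preserves $F$, and hence
all the actions. Because $M$ is connected and all these functions are
analytic, $Y_jF=0$ and $Y_jI_{j'}=0$ on all of $M$. So the $Y_j$ commute, and
they are complete by Lemma~\ref{proper}. The time $2\pi$ map of $Y_j$ is
analytic. So it is enough to show that it is the identity near $m_*$.

Take a trajectory of $Y_j$ that stays close to $m_*$ for $0\leq t\leq2\pi$.
Along it, for $z\notin\gamma_j+\Lambda$, solve
$$ \partial_tG(z,t)=\cB_j(z,t)\,G(z,t),\qquad G(z,0)=1 . $$
The matrix $G$ is invertible, holomorphic and $2\pi i$-periodic in $z$. By
\eqref{action flow} and \eqref{B shift},
\begin{equation} \label{G}
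 L(z,t)=G(z,t)\,L(z,0)\,G(z,t)^{-1},\qquad
 G(z+2\ell,t)=e^{2X(t)}G(z,t)\,e^{-2X(0)} .
\end{equation}

The restrictions of $\cB_j$ to the inside and to the outside of $\gamma_j$
extend holomorphically across $\gamma_j$, because we may move the contour. The
polar part of $B_w(z)$ is $2\Pi_j(w)/(z-w)$. So Cauchy's formula gives
$$ \cB_j^{\rm in}-\cB_j^{\rm out}=-i\Pi_j \qquad\text{near }\gamma_j . $$
Let $G^{\rm in}$ and $G^{\rm out}$ be the corresponding extensions of $G$. By
\eqref{G}, $\Pi_j(z,t)\,G^{\rm out}=G^{\rm out}\,\Pi_j(z,0)$. Therefore
$G^{\rm out}\exp(-it\Pi_j(z,0))$ solves the same initial value problem as
$G^{\rm in}$, and the two are equal. At $t=2\pi$ the exponential is the
identity. So $G(\cdot,2\pi)$ is entire.

By \eqref{G}, the term $e^{mz}$ can occur in the Fourier series of
$G_{ab}(\cdot,2\pi)$ only if $x_a(2\pi)-x_b(0)=m\ell$. Since $G$ is
invertible, the increasing sequences $(x_a(2\pi))_{a\in\Z}$ and
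$(x_a(0))_{a\in\Z}$ have the same range. So $x_a(2\pi)=x_{a+s}(0)$ for some
$s\in\Z$. Summing over $a=1,\dots,n$ gives $0=s\ell$. Thus $x(2\pi)=x(0)$, and
$G(\cdot,2\pi)$ is a constant diagonal matrix. By \eqref{G}, the diagonal of
$L$ returns to its initial value. Hence $p(2\pi)=p(0)$.
\end{proof}

The next lemma identifies the local model.

\begin{Lemma} \label{weights}
There are linear Darboux coordinates $(\xi,\eta)$ on $T_{m_*}M$ in which the
quadratic part of $I_j$ is $\frac12(\xi_j^2+\eta_j^2)$ for every $j$.
\end{Lemma}

\begin{proof}
Define real linear maps $b_j\colon T_{m_*}M\to\C$ by
$$ b_j(\delta)=(\psi_j^+)^*\,\big(d_{m_*}L(z_j)\,\delta\big)\,\psi_j^- . $$
If $\delta$ changes only the momenta, then $b_j(\delta)$ is a fixed positive
multiple of $\sum_a\delta p_a\,\overline{\psi^+_{j,a}}\,\psi^-_{j,a}$. The
numbers $\overline{\psi^+_{j,a}}\,\psi^-_{j,a}$ are non-zero and add up to
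zero, so they are not all equal. Hence $b_j\neq0$.

At $m_*$, Lemma~\ref{equilibrium}(3) and the residue theorem show that
$\cB_j=-i\Pi_j$ inside $\gamma_j$ and that $\cB_j=0$ outside the translates of
$\gamma_j$. Linearize \eqref{action flow} at $m_*$ with $z=z_{j'}$:
$$ \frac{d}{dt}\,\delta L=[\cB_j,\delta L]+[\delta\cB_j,L] . $$
Take the matrix element between $\psi_{j'}^+$ and $\psi_{j'}^-$. These vectors
have the same eigenvalue, so the second commutator contributes nothing. For
$j'\neq j$, the matrix $\cB_j(z_{j'})$ is either zero or a multiple of an
orthogonal projection into a different eigenspace. It follows that the
linearized flow of $Y_j$ multiplies $b_j$ by $e^{-it}$ and fixes the other
$b_{j'}$.

So, for each $j$, the representation $T_{m_*}M$ contains a plane that is
rotated with unit speed by the $j$th circle and is fixed by the others. These
$n-1$ representations are irreducible and pairwise non-isomorphic. So the
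planes are symplectically orthogonal, and they span $T_{m_*}M$. In suitable
Darboux coordinates, the quadratic part of $I_j$ is therefore
$\pm\frac12(\xi_j^2+\eta_j^2)$. The sign is positive because $I_j\geq0$.
\end{proof}

\section{Proof of the main result}
\label{sec:liouville}

Karshon and Ziltener \cite{KZ} proved that a Hamiltonian action of a compact
group on a contractible manifold, with a proper momentum map, is equivariantly
symplectomorphic to a linear action. Together with Lemmas~\ref{proper},
\ref{periodic} and~\ref{weights}, this gives Theorem~\ref{main} with a smooth
chart. (For toric actions see also \cite{KL}.) Their proof modifies the
primitive of $\omega$ by a cut-off construction, which destroys analyticity.
In the following version of their argument, we instead correct the Liouville
vector field by a generator of the torus action.

\begin{Proposition}[Local to global] \label{local global}
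Let $(M,\omega)$ be a connected real analytic symplectic manifold of dimension
$2d$ such that $\omega$ has an analytic primitive. Let $(\R/2\pi\Z)^d$ act
analytically on $M$, with a proper momentum map $I$. Let $m_*$ be a fixed point
with $I(m_*)=0$. Suppose that, in some linear Darboux coordinates on
$T_{m_*}M$, the quadratic part of each $I_j$ is
$I_j^0=\frac12(\xi_j^2+\eta_j^2)$. Then there is an analytic
symplectomorphism $\Psi$ from $T_{m_*}M$ onto $M$ such that $I\circ\Psi=I^0$.
\end{Proposition}

\begin{proof}
Let $Y_j$ be the generators of the action, so that $\iota(Y_j)\omega=-dI_j$.
Averaging gives an invariant analytic primitive $\lambda$ of $\omega$. The
function $\lambda(Y_j)-I_j$ is constant by Cartan's formula, and it vanishes
at $m_*$. So the invariant vector field $Z$ defined by
$\iota(Z)\omega=\lambda$ satisfies
\begin{equation} \label{Liouville}
 \cL_Z\omega=\omega,\qquad Z I_j=I_j .
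\end{equation}
The torus fixes no non-zero vector in $T_{m_*}M$, so $Z(m_*)=0$. The linear
part of $Z$, minus $\frac12\operatorname{id}$, is infinitesimally symplectic
and commutes with the torus. It is therefore the linear part of
$\sum t_jY_j$ for some constants $t_j$. Replace $Z$ by $Z-\sum t_jY_j$. Then
\eqref{Liouville} still holds, and the linear part of $Z$ is
$\frac12\operatorname{id}$.

The flow $\Phi_t$ of $Z$ satisfies $I\circ\Phi_t=e^tI$. Since $I$ is proper,
this flow is defined for all real $t$. The eigenvalues of the linear part of
$Z$ are equal and non-zero. So Poincar\'e's linearization theorem \cite{Ar}
gives an analytic diffeomorphism $\Psi$ from a ball about the origin in
$T_{m_*}M$ onto a neighbourhood of $m_*$, with $d_0\Psi=\operatorname{id}$,
that conjugates multiplication by $e^{t/2}$ to $\Phi_t$. Extend it to all of
$T_{m_*}M$ by
$$ \Psi(\delta)=\Phi_t\big(\Psi(e^{-t/2}\delta)\big)\qquad\text{for large }t . $$
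The extension is an injective analytic local diffeomorphism, and
$\Psi(e^{t/2}\delta)=\Phi_t(\Psi(\delta))$ for all $t$ and $\delta$.

By \eqref{Liouville}, both $\Psi^*\omega$ and $I\circ\Psi$ are homogeneous of
degree two under dilations. Being smooth at the origin, they equal their
leading terms. That is, $\Psi^*\omega=\omega_{m_*}$ and $I\circ\Psi=I^0$.
Since $I^0$ is proper, so is $\Psi$. Its image is thus closed as well as open,
and so it is all of $M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The manifold $M$ is convex, and $\sum p_a\,dx_a$ is an analytic primitive of
$\omega$. By Lemma~\ref{periodic}, $I$ is the momentum map of an analytic torus
action. It is proper by Lemma~\ref{proper}. Lemmas~\ref{equilibrium}
and~\ref{weights} supply the remaining hypotheses of
Proposition~\ref{local global}. We take $(\xi,\eta)=\Psi^{-1}$.

By Lemmas~\ref{periodic} and~\ref{energy}, $H$ and the coefficients of the
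characteristic polynomial of $L(z)$ are invariant under the torus. An
invariant analytic function on $\R^{2n-2}$ is determined by its restriction to
$\{\eta=0\}$, and this restriction is even in each $\xi_j$. So it is an
analytic function of $(I_1,\dots,I_{n-1})$ on the closed orthant.
\end{proof}

\end{document}
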